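# The regularity threshold for the existence of KAM tori is (3d+1)/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a nearly integrable Hamiltonian system with $d$ degrees of freedom, a perturbation small in $C^{2d-\varepsilon}$ can destroy any prescribed invariant torus. We prove that it cannot destroy most of them: Kolmogorov's theorem on an almost full measure set of invariant tori holds in $C^r$ for every $r>(3d+1)/2$. This exponent is sharp. Below it there are arbitrarily small perturbations with no KAM torus of any frequency. For potential perturbations the sharp exponent is $3d/2$, and for area-preserving twist maps it is $5/2$.

## 1. Introduction

Let $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, and let $C^r$ denote the Hölder classes. A **KAM torus** of a Hamiltonian flow or a symplectic map is an invariant graph of a Lipschitz closed one-form $p$ whose induced dynamics $\phi^t$ on the base satisfies
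$$\phi^t(U(\theta))=U(\theta+t\omega)$$
for some vector $\omega$ and some bi-Lipschitz homeomorphism $U$. No arithmetic condition is imposed on $\omega$. After composing with an automorphism of the torus, we may assume that $U-\mathrm{id}$ is periodic.

### Known results

Since Moser [Mo], a basic question has been how many derivatives of $P$ must be small for $h(y)+P(x,y)$ to have invariant tori.

* A torus with a prescribed, suitably Diophantine frequency persists for $r>2d$ (Pöschel [P1], Salamon [Sa]). For the best frequencies, $C^{2d}$ with a Dini condition suffices [Al, Pa].
* A set of tori of almost full measure persists for $r>2d$ (Bounemoura [Bo], Koudjinan [Ko], improving Pöschel [P2]).
* Any prescribed torus can be destroyed for $r<2d$ (Cheng and Wang [CW]), even by a trigonometric polynomial potential (Wang [W2]).
* For twist maps, suitable invariant curves persist in $C^{3+\varepsilon}$, and even in $C^3$ [R2, H1, H2]. A prescribed curve can be destroyed in $C^{3-\varepsilon}$ [H1].
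* Herman [H3] destroyed all invariant Lagrangian graphs of an integrable map of $T^*\mathbb T^n$ by $C^{n+2-\varepsilon}$-small perturbations of its generating function; see also [W1]. With $d=n+1$, this corresponds to $r<d+1$.

The results of [P3, TL] on vector fields on tori weaken pointwise regularity to regularity of $L^2$ type, with the same number of derivatives.

The exponents $2d$ and $3$ are usually described as optimal. However, the counterexamples that reach them fix the frequency before choosing the perturbation. They leave the existence of tori undecided between $d+1$ and $2d$.

### New results

**Theorem A.** Let $d\ge2$, let $B\subset\mathbb R^d$ be bounded and open, and let $h$ be real-analytic near $\bar B$ with $\det D^2h\ne0$. Assume one of the following:

1. $r>(3d+1)/2$ and $P\in C^r(\mathbb T^d\times\mathbb R^d)$;
2. $r>3d/2$ and $P\in C^r(\mathbb T^d)$ does not depend on $y$.

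For every $\eta>0$ there is $\varepsilon_0=\varepsilon_0(h,B,r,\eta)>0$ such that, if $\|P\|_{C^r}\le\varepsilon_0$, then $h+P$ has a family of KAM tori in $\mathbb T^d\times B$ covering every fibre $\{x\}\times B$ up to a set of measure $\eta$. These tori are $C^d$ graphs, their frequencies are Diophantine, and their conjugacies are $C^1$ diffeomorphisms.

By [CW], the set of surviving frequencies must depend on $P$ when $r<2d$.

**Corollary B.** Let $n\ge1$ and $\ell>3n/2+1$. Let $B\subset\mathbb R^n$ and $h$ be as above, and put $F_0(x,y)=(x+\nabla h(y),y)$. Given $\eta>0$, every exact symplectic map sufficiently $C^\ell$-close to $F_0$ on a fixed neighbourhood of $\mathbb T^n\times\bar B$ has KAM tori covering $\mathbb T^n\times B$ up to measure $\eta$. In particular, Moser's twist theorem for exact area-preserving maps holds in $C^\ell$ for every $\ell>5/2$.

For the converse, we use mechanical systems and the standard-like maps
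$$F_V(x,y)=(x+y-\nabla V(x),\;y-\nabla V(x)),\qquad x\in\mathbb T^n .$$

**Theorem C.**

1. Let $d\ge2$ and $2\le r<3d/2$. For a dense $G_\delta$ set of $V\in C^r(\mathbb T^d)$, the Hamiltonian $\frac12|y|^2+V(x)$ has no KAM torus.
2. Let $n\ge1$ and $2\le r<3n/2+2$. For a dense $G_\delta$ set of $V\in C^r(\mathbb T^n)$, the $C^{r-1}$ map $F_V$ has no KAM torus.
3. For each $d\ge2$ there is an analytic $h$ with positive definite Hessian such that, for every $r<(3d+1)/2$ and every bounded $B$, there are arbitrarily $C^r$-small $P$ for which $h+P$ has no KAM torus in $\mathbb T^d\times B$.

Thus all three exponents are sharp. The threshold for the measure statement does not change if one allows only smooth perturbations and counts all invariant graphs, whatever their dynamics.

**Theorem D.** Let $r<3n/2+2$ and $\eta>0$. There is $V\in C^\infty(\mathbb T^n)$ with $\|V\|_{C^r}<\eta$ such that the union of all invariant Lipschitz Lagrangian graphs of $F_V$ has measure at most $\eta$ in $\mathbb T^n\times[0,1]^n$.

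We do not treat the endpoint exponents. We also do not decide whether the systems in Theorem C retain invariant graphs that are not KAM tori.

### Ideas

The following heuristic, in the spirit of Chirikov's overlap criterion [Ch], explains the exponents. A resonance $k$ of a potential $V$ has width about $|\hat V_k|^{1/2}$. The examples in [CW, W2] spend the whole $C^r$ norm on one resonance. Parseval's identity prevents this from happening at all resonances at once:
$$\sum_{|k|\sim K}|\hat V_k|^{1/2}\le CK^{3d/4-r/2}.$$
This suggests the exponent $3d/2$. Allowing $P$ to vary in $y$ on the scale $1/K$ costs another half derivative.

The difficulty is that the relevant Fourier coefficients are taken in the angle coordinates of each torus, and these depend very roughly on the frequency. Section 2 overcomes this by an induction on scales. Its conclusion is a rough-coefficient analogue of the velocity averaging lemma [GLPS].

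Section 3 combines this estimate with Moser's analytic smoothing method. It uses Bounemoura's observation [Bo] that the graphs depend more regularly on the frequency than the conjugacies do. Theorem C is proved by comparing two independent random potentials through an identity of Lasry–Lions type [LL].

## 2. An averaging lemma

For $k\in\mathbb Z^d\setminus\{0\}$ put $\alpha_k(\omega)=|k\cdot\omega|/|k|$.

**Lemma 1.** For every $\kappa\in(0,1)$ there is $\varepsilon=\varepsilon(d,\kappa)>0$ with the following property. Let $\Omega\subset\mathbb R^d$ be a bounded Borel set, let $0<\rho_*\le1$, and let $\Lambda\ge1$. Suppose that $C^1$ diffeomorphisms $\Theta_\omega$ of $\mathbb T^d$ and functions $g_\omega$ are given, measurably in $\omega\in\Omega$, with
$$\|D\Theta_\omega-I\|_\infty\le\varepsilon,\qquad\|g_\omega\|_2\le1 .$$
Put $Y_\omega=(D\Theta_\omega)^{-1}\omega$. Suppose that for all $\omega,\omega'\in\Omega$, with $\Delta=\max(|\omega-\omega'|,\rho_*)$,
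$$\|Y_\omega-Y_{\omega'}-(\omega-\omega')\|_\infty\le\varepsilon\Delta,\qquad \|g_\omega-g_{\omega'}\|_2\le\Lambda\Delta .$$
Then the Fourier coefficients $c_k(\omega)$ of $g_\omega\circ\Theta_\omega^{-1}$ satisfy
$$\int_\Omega\sum_{k\ne0}\frac{\rho^2}{\rho^2+\alpha_k(\omega)^2}\,|c_k(\omega)|^2\,d\omega\le C\Lambda\rho^{1-\kappa}\qquad(\rho_*\le\rho\le1),$$
where $C$ depends only on $d$, $\kappa$ and $\operatorname{diam}\Omega$.

*Proof.* For a bounded vector field $Y$ on $\mathbb T^d$, define
$$N_\rho(g,Y)^2=\inf_{c\in\mathbb R,\ S\in H^1}\Big(\|g-c-Y\cdot\nabla S\|_2^2+\rho^2\|\nabla S\|_2^2\Big).$$
We use four elementary properties.

* **(N1)** $N_\rho(\cdot,Y)$ is a seminorm, is bounded by the $L^2$ norm, and is nondecreasing in $\rho$.
* **(N2)** If $\|Y-Y'\|_\infty\le\rho$, then $N_\rho(g,Y')\le2N_\rho(g,Y)$. To see this, use the same $c$ and $S$.
* **(N3)** Transporting $g$ and $Y$ by a diffeomorphism $\Theta$ with $\|D\Theta-I\|_\infty\le\frac12$ changes $N_\rho$ by at most a factor depending on $d$.
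* **(N4)** For a constant field, minimizing each Fourier mode separately gives
$$N_\rho(g,\omega)^2=\sum_{k\ne0}\frac{\rho^2}{\rho^2+\alpha_k(\omega)^2}|\hat g_k|^2 .$$

By (N3) and (N4), it suffices to bound $\int_\Omega N_\rho(g_\omega,Y_\omega)^2d\omega$. We may assume that $\Omega$ lies in a unit cube.

Let $A\ge2$ be an integer to be chosen, and put $\rho_i=A^{-i}$ and $\varepsilon=1/(3\sqrt d\,A)$. Divide the unit cube into cubes $Q$ of side $\rho_i$, and set
$$I_i=\sum_{Q\cap\Omega\ne\emptyset}|Q|\sup_{\omega\in Q\cap\Omega}N_{\rho_i}(g_\omega,Y_\omega)^2\le1 .$$
We claim that, for a constant $C_0\ge1$ depending **only on $d$**,
$$I_{i+1}\le \frac{C_0}{A}I_i+C_0\Lambda^2\rho_i^2\qquad\text{whenever }\rho_i\ge\rho_* .\tag{2.1}$$

Fix a cube $Q$ of side $\rho=\rho_i$ and a point $\omega_0\in Q\cap\Omega$. Put $\tilde g=g_{\omega_0}\circ\Theta_{\omega_0}^{-1}$. For $\omega\in Q\cap\Omega$, the field
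$$D\Theta_{\omega_0}Y_\omega=\omega_0+D\Theta_{\omega_0}(Y_\omega-Y_{\omega_0})$$
differs from the constant $\omega$ by at most $3\varepsilon\sqrt d\,\rho=\rho/A$. By (N1)–(N3),
$$N_{\rho/A}(g_\omega,Y_\omega)\le C\,N_{\rho/A}(\tilde g,\omega)+C\Lambda\rho .\tag{2.2}$$

By (N4), the function $\omega\mapsto N_{\rho/A}(\tilde g,\omega)$ varies by at most a dimensional factor on each subcube of side $\rho/A$. So we may replace its supremum on a subcube by its mean square over that whole subcube. Moreover,
$$\frac1{|Q|}\int_Q\frac{(\rho/A)^2}{(\rho/A)^2+\alpha_k(\omega)^2}\,d\omega\le\frac CA\,\frac{\rho^2}{\rho^2+\alpha_k(\omega_0)^2}.$$
Indeed, if $\alpha_k(\omega_0)\le2\sqrt d\,\rho$, integrate first in the direction of $k$. Otherwise $\alpha_k\ge\alpha_k(\omega_0)/2$ throughout $Q$.

By (2.2), (N4) and (N3), the subcubes of $Q$ therefore contribute at most
$$C|Q|\big(A^{-1}N_\rho(g_{\omega_0},Y_{\omega_0})^2+\Lambda^2\rho^2\big)$$
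to $I_{i+1}$. This proves (2.1).

Choose $A$ with $A^\kappa\ge2C_0$, and let $J_i=I_i/(\Lambda\rho_i)^{1-\kappa}$. Up to and including the first index with $\Lambda\rho_i\le1$, we have $J_i\le A$. From that index on, (2.1) gives $J_{i+1}\le J_i/2+C_0A$ as long as $\rho_i\ge\rho_*$. Hence $J_i\le2C_0A$ for all $\rho_i\ge\rho_*$. Monotonicity in $\rho$ completes the proof. ∎

## 3. Proof of Theorem A

### 3.1. Set-up

Finitely many small disjoint balls cover $B$ up to arbitrarily small measure. We may therefore assume that $B$ is a ball and that $\nabla h$ is a diffeomorphism near $\bar B$. Write $y_\omega=(\nabla h)^{-1}(\omega)$.

Put $\beta=1$ in case 1 and $\beta=0$ in case 2, and write
$$r=\frac{3d+\beta}2+4\delta .$$
Decreasing $r$ if necessary, we assume $0<\delta\le1$. Fix $\kappa\in(0,1)$ and $\lambda\in(0,1/32)$ such that, with $\nu=d+\kappa$,
$$\kappa+2\kappa\nu\le\delta,\qquad(1-32\lambda)(\nu+2\delta)\ge\nu+\delta .\tag{3.1}$$
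Note that $r>3$ and $r-1\ge\nu+\delta$.

Let $\Omega_0$ consist of those $\omega\in\nabla h(B)$ that lie at distance at least $\gamma$ from the boundary and satisfy $\alpha_k(\omega)\ge\gamma|k|^{-\nu}$ for all $k\ne0$. Since $\nu>d$, we have $|\nabla h(B)\setminus\Omega_0|\to0$ as $\gamma\to0$. Fix a small $\gamma$.

Put $s_j=s_0\lambda^j$. In this section, constants may depend on $h,B,r,\kappa,\lambda,\gamma$, but not on $j,\omega,P$ or $s_0$. The number $s_0$ is chosen last, sufficiently small.

Let $|\cdot|_s$ be the supremum norm on the strip $\mathbb T^d_s=\{\max_i|\operatorname{Im}x_i|<s\}$, and let $|\cdot|_0$ be the supremum norm on $\mathbb T^d$. Write $\partial_\omega=\omega\cdot\nabla$. Let $\partial_\omega^{-1}g$ be the mean-zero solution of $\partial_\omega S=g-\int g$. Rüssmann's estimate [R1] (see also [Sa]) says that, for $\omega\in\Omega_0$ and $0<s\le1$,
$$|\partial_\omega^{-1}g|_{s/2}\le Cs^{1-\nu}|g|_s,\qquad|\nabla\partial_\omega^{-1}g|_{s/2}\le Cs^{-\nu}|g|_s .\tag{3.2}$$

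Assume $\|P\|_{C^r}\le\varepsilon_0:=s_0^{r+1}$. Take a real kernel whose Fourier transform is smooth, compactly supported and equal to $1$ near $0$. Put $P_0=0$. For $j\ge1$, let $P_j$ be the convolution of $P$ with this kernel at scale $s_j$. Write
$$H_j=h+P_j,\qquad f_j=P_{j+1}-P_j .$$
The $P_j$ are entire and converge to $P$ in $C^2$. The standard smoothing estimates give, wherever the imaginary parts of $x$ and $y$ are at most $s_j$,
$$|f_j|\le s_j^r,\qquad|\partial_yf_j|\le\beta s_j^{r-1},\qquad|D^iP_j|+|D^iP_{j+1}|\le s_0\quad(i\le3).\tag{3.3}$$

### 3.2. The inductive statement

We construct decreasing Borel sets $\Omega_j$. For each $\omega\in\Omega_j$ we construct, measurably in $\omega$, a number $E_j$, a closed one-form $p_j$, and a map $\Theta_j$ with $\Theta_j-\mathrm{id}$ periodic. Both $p_j$ and $\Theta_j$ are real-analytic on $\mathbb T^d_{2s_j}$. With $X_j(x)=\partial_yH_j(x,p_j(x))$, we require
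$$|H_j(\cdot,p_j)-E_j|_{s_j}\le s_j^{2\nu+\delta},\qquad|D\Theta_jX_j-\omega|_{s_j}\le s_j^{\nu+\delta},\tag{3.4}$$
and, for $i<j$,
$$|p_{i+1}-p_i|_{2s_{i+1}}\le C_1s_i^{\nu+\delta},\qquad|\Theta_{i+1}-\Theta_i|_{2s_{i+1}}\le C_1s_i^{1+\delta}.\tag{3.5}$$
We start with $p_0=y_\omega$, $\Theta_0=\mathrm{id}$ and $E_0=h(y_\omega)$.

Suppose that the construction has been made up to level $j$. Cauchy's estimates and (3.3) give
$$|p_j-y_\omega|_{s_j}+|Dp_j|_{s_j}+|D\Theta_j-I|_{s_j}\le Cs_0^\delta,\qquad|X_{i+1}-X_i|_0\le Cs_i^{\nu+\delta}\quad(i<j).\tag{3.6}$$
In particular, (3.3) applies along the graph of $p_j$ over $\mathbb T^d_{s_j}$. The inverse $U_j=\Theta_j^{-1}$ is analytic on $\mathbb T^d_{s_j/2}$, and both $\Theta_j$ and $U_j$ at most double imaginary parts.

### 3.3. Dependence on the frequency

Put $\vartheta=s_0^{\delta/2}$. Primes refer to a second frequency $\omega'$.

**Lemma 2.** For $\omega,\omega'\in\Omega_j$ and $\Delta=\max(|\omega-\omega'|,s_j^\nu)$,
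$$|p_j'-p_j|_0\le C\Delta,\qquad|X_j'-X_j-(\omega'-\omega)|_0\le C\vartheta\Delta .$$

*Proof.* For $i\le j$ put
$$a_i=|p_i'-p_i|_{s_i},\qquad R_i=s_0^\delta a_i+s_i^{-\nu}a_i^2+s_i^{\nu+\delta}.$$
Since $p_i'-p_i$ is closed, we can write $U_i^*(p_i'-p_i)=\xi+\nabla S$, with $\xi$ constant and $S$ periodic. Then $|\xi|+|\nabla S|_{s_i/2}\le Ca_i$.

Subtract the first relations in (3.4) for $\omega$ and $\omega'$, apply Taylor's formula, and use the second relation. This gives
$$|\partial_\omega S-\text{const}|_{s_i/2}\le C(a_i^2+s_i^{2\nu+\delta}).$$
By (3.2), $|\nabla S|_{s_i/4}\le CR_i$. Using (3.6) and (3.3), we obtain
$$|p_i'-p_i-\xi|_{s_i/8}\le CR_i,\qquad|X_i'-X_i-D^2h(y_\omega)\xi|_0\le CR_i .\tag{3.7}$$

To identify $\xi$, note that (3.4) gives, on the real torus,
$$\big(D\Theta_i(X_i'-X_i)\big)\circ U_i'=\partial_{\omega'}(\Theta_i\circ U_i')-\omega+O(s_i^{\nu+\delta}).$$
The mean of $\partial_{\omega'}(\Theta_i\circ U_i')$ is $\omega'$. Hence $D^2h(y_\omega)\xi=\omega'-\omega+O(R_i)$. Together with (3.7) and (3.5), this yields
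$$|X_i'-X_i-(\omega'-\omega)|_0\le CR_i,\qquad a_{i+1}\le C_2(|\omega-\omega'|+R_i),\tag{3.8}$$
the second inequality for $i<j$. We may also assume $a_0\le C_2|\omega-\omega'|$.

Call $i\le j$ *admissible* if $2C_2|\omega-\omega'|\le\vartheta s_i^\nu$. We claim that $a_i\le\vartheta s_i^\nu$ for every admissible $i$. This holds for $i=0$. If it holds for $i$, then $R_i\le3\vartheta^2s_i^\nu$. If $i+1$ is admissible, (3.8) then gives the claim for $i+1$, provided $6C_2\vartheta\le\lambda^\nu$.

Let $i$ be the largest admissible index. Either $i=j$ or $i+1$ is not admissible. In both cases $\vartheta s_i^\nu\le C\Delta$. Thus $a_i\le C\Delta$ and $R_i\le C\vartheta\Delta$, so the asserted bounds hold at level $i$. Between levels $i$ and $j$, the forms and vector fields change by at most
$$Cs_i^{\nu+\delta}\le C\vartheta^2s_i^\nu\le C\vartheta\Delta .$$

If no index is admissible, then $\vartheta s_0^\nu\le C\Delta$. The same argument applies starting from level $0$, where $X_0=\omega$. ∎

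### 3.4. The improved small divisor estimate

Write $s=s_j$, and drop the index $j$ from $p,\Theta,U,E,f$. Put
$$S_\omega=\partial_\omega^{-1}\big(f(\cdot,p)\circ U\big).$$
Estimate (3.2) gives only $|\nabla S_\omega|_{s/4}\le Cs^{r-\nu}$, which is the source of the classical condition $r>2\nu$.

**Lemma 3.** There is a Borel set $\Omega_{j+1}\subset\Omega_j$ with $|\Omega_j\setminus\Omega_{j+1}|\le Cs^\delta$ on which
$$|\nabla S_\omega|_{8\lambda s}\le s^{\nu+\delta}.$$

*Proof.* Apply Lemma 1 with
$$g_\omega=s^{-r}f(\cdot,p),\qquad\rho_*=s^\nu,\qquad\Lambda=Cs^{-\beta}.$$
By (3.4), $Y_\omega=X_j+O(s^{\nu+\delta})$. The hypotheses of Lemma 1 therefore follow from Lemma 2, (3.3) and (3.6) when $s_0$ is small.

Divide the conclusion of Lemma 1 by $\rho$ and sum over dyadic $\rho\in[s^\nu,1]$. Since the $\alpha_k$ are uniformly bounded,
$$\int_{\Omega_j}\sum_{k\ne0}\frac{|c_k|^2}{\max(\alpha_k,s^\nu)}\,d\omega\le Cs^{-\beta-\kappa\nu}.$$
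Let $L=s^{-1-\kappa}$. For $0<|k|\le L$ we have $\alpha_k\ge\gamma s^{\nu+\kappa\nu}$ on $\Omega_j$. Consequently
$$\int_{\Omega_j}\sum_{0<|k|\le L}\frac{|c_k|^2}{\alpha_k}\le Cs^{-\beta-2\kappa\nu},\qquad\int_{\Omega_j}\sum_{0<|k|\le L}\frac1{\alpha_k}\le CL^d\log L\le Cs^{-d-2\kappa\nu}.$$
Analyticity gives $|c_k|\le e^{-\pi s|k|}$, so $\sum_{|k|>L}|c_k|/\alpha_k\le C$.

Now $|\nabla S_\omega|_0\le s^r\sum_{k\neq0}|c_k|/\alpha_k$. By Cauchy–Schwarz and (3.1),
$$\int_{\Omega_j}|\nabla S_\omega|_0\,d\omega\le Cs^{\,r-(d+\beta)/2-2\kappa\nu}=Cs^{\,d+4\delta-2\kappa\nu}\le Cs^{\nu+3\delta}.$$
Define $\Omega_{j+1}$ by the condition $|\nabla S_\omega|_0\le s^{\nu+2\delta}$. Markov's inequality gives the measure bound.

Finally, $|\nabla S_\omega|_{s/4}\le Cs^{r-\nu}\le1$. On $\Omega_{j+1}$, the three-lines theorem and (3.1) give
$$|\nabla S_\omega|_{8\lambda s}\le s^{(1-32\lambda)(\nu+2\delta)}\le s^{\nu+\delta}.\qquad∎$$

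### 3.5. The Newton step

Let $\omega\in\Omega_{j+1}$, and put
$$e=H_{j+1}(\cdot,p)-E,\qquad\tilde e=D\Theta\,\partial_yH_{j+1}(\cdot,p)-\omega,\qquad M=D\Theta\,\partial_y^2H_{j+1}(\cdot,p)\,D\Theta^{T}.$$
Since $r-1\ge\nu+\delta$, we have $|\tilde e|_s\le Cs^{\nu+\delta}$.

Let $S=-\partial_\omega^{-1}(e\circ U)$. The function $e$ is the sum of the old error in (3.4) and $f(\cdot,p)$. Apply (3.2) to the first term and Lemma 3 to the second. We get
$$|\nabla S|_{8\lambda s}\le Cs^{\nu+\delta}.$$

The mean of $M\circ U$ is close to the invertible matrix $D^2h(y_\omega)$. We can therefore choose $\xi\in\mathbb R^d$ so that
$$v=\tilde e\circ U+(M\circ U)(\xi+\nabla S)$$
has mean zero. Then $|\xi|+|v|_{8\lambda s}\le Cs^{\nu+\delta}$. By (3.2), $w=-\partial_\omega^{-1}v$ satisfies
$$|w|_{4\lambda s}\le Cs^{1+\delta},\qquad|Dw|_{4\lambda s}\le Cs^\delta .$$
On $\mathbb T^d_{2\lambda s}$ define
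$$p_{j+1}=p+D\Theta^T(\xi+\nabla S\circ\Theta),\qquad\Theta_{j+1}=\Theta+w\circ\Theta .$$
The form $p_{j+1}$ is closed, and (3.5) holds for $i=j$. The constants in this step use (3.6) only through the smallness of its right-hand side. Hence $C_1$ can be fixed before $s_0$.

By Taylor's formula and the definition of $S$,
$$H_{j+1}(\cdot,p_{j+1})=E+e+(\omega+\tilde e)\cdot(\xi+\nabla S\circ\Theta)+O(s^{2\nu+2\delta})=E_{j+1}+O(s^{2\nu+2\delta}),$$
where $E_{j+1}=E+\int e\circ U+\omega\cdot\xi$. Similarly,
$$D\Theta_{j+1}X_{j+1}=(I+Dw\circ\Theta)\big(\omega+v\circ\Theta+O(s^{2\nu+2\delta})\big)=\omega+O(s^{\nu+2\delta}).$$
For small $s_0$, the spare factor $s^\delta$ absorbs the constants and the powers of $\lambda$. This proves (3.4) at level $j+1$.

### 3.6. Conclusion

Let $\Omega_\infty=\bigcap_j\Omega_j$. Then $|\Omega_0\setminus\Omega_\infty|\le Cs_0^\delta$. For $\omega\in\Omega_\infty$, (3.5) and Cauchy's estimates show that $p_j\to p_\omega$ in $C^d$ and $\Theta_j\to\Theta_\omega$ in $C^1$. By (3.6), $\Theta_\omega$ is a diffeomorphism.

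With $H=h+P$, the limit of (3.4) is
$$H(x,p_\omega(x))=\text{const},\qquad D\Theta_\omega(x)\,\partial_yH(x,p_\omega(x))=\omega .$$
A Lagrangian graph contained in an energy level is invariant. So the graph of $p_\omega$ is a KAM torus. For small $s_0$ it lies in $\mathbb T^d\times B$.

Fix $x$, and consider on $\Omega_\infty$ the map
$$\omega\longmapsto\nabla h(p_\omega(x))=\partial_yH(x,p_\omega(x))-\partial_yP(x,p_\omega(x)).$$
Letting $j\to\infty$ in Lemma 2 shows that it differs from the identity by a $C\vartheta$-Lipschitz map. Its image is therefore a subset of $\nabla h(B)$ of measure at least $(1-C\vartheta)^d|\Omega_\infty|$. Pull back by $\nabla h$, and choose first $\gamma$ and then $s_0$ small. This proves Theorem A. ∎

## 4. Maps and flows

Let $k(t,x,y)$, $0\le t\le1$, be a Hamiltonian on $T^*\mathbb T^n$ that vanishes near $t=0,1$ and has time-one map $G$. Then $h(y)+k(t,x-t\nabla h(y),y)$ has time-one map $F_0\circ G$. Extend this function periodically in $t$, and consider
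$$\mathcal H=\exp\big(I+h(y)+k(t,x-t\nabla h(y),y)\big).\tag{4.1}$$
This is an autonomous Hamiltonian with $d=n+1$ angles $(x,t)$ and actions $(y,I)$. For $k=0$, its Hessian determinant in the actions is $e^{d(I+h)}\det D^2h$, and its Hessian is positive definite if $D^2h$ is. On each energy level, $\dot t$ is a positive constant and the return map to $\{t=0\}$ is $F_0\circ G$.

A KAM torus of $\mathcal H$ cuts $\{t=0\}$ in a KAM torus of $F_0\circ G$ of the same regularity. Indeed, let $\Theta=U^{-1}$. The function $\varphi=\Theta_d-t$ is constant along orbits. So $\Theta-\varphi\,\omega/\omega_d$ is another conjugacy, and its last component is $t$. It therefore restricts to $\{t=0\}$.

**Proof of Corollary B.** We may assume that $B$ is a ball and that $\ell$ is not an integer. If $F$ is the given map, then $G=F_0^{-1}\circ F$ has a generating function $W$, periodic in $x$:
$$G(x,y)=(X,Y)\iff X=x+\partial_YW(x,Y),\quad y=Y+\partial_xW(x,Y).$$
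Cut $W$ off outside a neighbourhood of $\bar B$. The number $\varepsilon=\|W\|_{C^{\ell+1}}$ is then as small as we wish. We construct a Hamiltonian for $G$ with norm $O(\varepsilon)$ in $C^r$, for any given $r<\ell+1$.

Let $W_0=0$, and let $W_j$ be the smoothing of $W$ at scale $2^{-j}$. Then $w_j=W_{j+1}-W_j$ satisfies
$$\|w_j\|_{C^i}\le C_i\,\varepsilon\,2^{j(i-\ell-1)}\qquad(i\ge0).\tag{4.2}$$
Let $G_j^t$ be generated by $W_j+tw_j$, and let $\pi_j^t(X,Y)=(x,Y)$ be the associated change of variables. By the implicit function theorem, these maps and their inverses have derivatives of order $i\ge1$, in space and time, of size $O(2^{j(i-1)})$. Composition with such maps preserves bounds of the form (4.2).

The isotopy $\Gamma_j^t=(G_j^0)^{-1}\circ G_j^t$ has Hamiltonian $w_j\circ\pi_j^t\circ G_j^0$. Thus the derivatives of order $i$ of $(\Gamma_j^t)^{\pm1}-\mathrm{id}$ are $O(\varepsilon2^{j(i-\ell)})$. Put
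$$\Psi_j^t=\Gamma_0^t\circ\dots\circ\Gamma_{j-1}^t,\qquad\text{so that}\quad\Psi_j^1=G_j^0 .$$
Dilate space and time by $2^j$. For $l<j$, the derivatives of each positive order of $(\Gamma_l^t)^{\pm1}-\mathrm{id}$ become $O(\varepsilon2^{-l(\ell-1)})$. These bounds are summable in $l$, so the dilated compositions have bounded derivatives. Hence $(\Psi_j^t)^{\pm1}$ also has derivatives $O(2^{j(i-1)})$.

Each term of
$$k=\sum_{j\ge0}w_j\circ\pi_j^t\circ G_j^0\circ(\Psi_j^t)^{-1}$$
therefore satisfies (4.2). The series converges in $C^r$ for $r<\ell+1$, with norm $O(\varepsilon)$. Its partial sums generate the isotopies $\Psi_j^t$, so its time-one map is $G$.

Reparametrize time so that $k$ vanishes near $t=0,1$. Since $\ell+1>(3d+1)/2$, Theorem A applies to (4.1) on $B\times(0,1)$, after cutting off the perturbation away from this set. Restrict the tori to $\{t=0\}$ and project along $I$. ∎

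**Part 2 of Theorem C implies part 3.** In (4.1), take $h=\frac12|y|^2$ and $k=\chi(t)V(x)$, where $\chi\in C_c^\infty(0,1)$ and $\int\chi=1$. Then $F_0\circ G=F_V$. On bounded sets, $\mathcal H-\exp(I+\frac12|y|^2)$ is $C^r$-small when $V$ is. Finally, $3n/2+2=(3d+1)/2$. ∎

## 5. Proof of Theorem C

We treat parts 1 and 2 together. The base is $\mathbb T^m$, where $m=d$ for flows and $m=n=d-1$ for maps. In both cases the threshold is
$$r_*=2d-m/2\ge3 .$$
For maps, $\int_0^T\cdots dt$ means the sum over integers $0\le t<T$, and $\phi=\phi^1$. We use the following notation.

| | flows | maps |
|---|---|---|
| $LS$ | $p\cdot\nabla S$ | $S\circ\phi-S$ |
| $L_\omega w$ | $\omega\cdot\nabla w$ | $w(\cdot+\omega)-w$ |
| $[k]_\omega$ | $\lvert k\cdot\omega\rvert$ | $\operatorname{dist}(k\cdot\omega,\mathbb Z)$ |

An *$M$-torus* is a KAM torus $(p,U,\omega)$ with $U(0)\in[0,1]^m$ for which $\|p\|_\infty$, $|\omega|$, and the Lipschitz constants of $p,U,U^{-1}$ are at most $M$. Every KAM torus is an $M$-torus for some integer $M$. Its invariant measure $\mu=U_*d\theta$ has density between $M^{-m}$ and $M^m$. We identify $\mu$ with this density.

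By Arzelà–Ascoli, the set of $V\in C^r$ having an $M$-torus is closed. It remains to prove that potentials without KAM tori are dense. In this section, constants may depend on $M$, but never on the potentials.

### 5.1. Comparing two tori

**Lemma 4.** Let $(p,U,\omega)$ and $(p',U',\omega')$ be $M$-tori for $C^2$ potentials $V$ and $V'$. Put $\Delta=\|p-p'\|_2$. Then:

* **(a)** $(V-V')\circ U=\text{const}+L_\omega w+Q$, with $w$ periodic, $\|\nabla w\|_2\le C\Delta$ and $\|Q\|_1\le C\Delta^2$.
* **(b)** $\Delta^2\le C\left|\int(V-V')\,d(\mu-\mu')\right|+C|\omega-\omega'|\Delta$.
* **(c)** $\left|\int LS\,d(\mu-\mu')\right|\le C\Delta\|\nabla S\|_2$ for every Lipschitz function $S$ on $\mathbb T^m$.

*Proof.* Write $p=\nabla u$ and $p'=\nabla u'$ on $\mathbb R^m$. We first show that, for constants $E,E'$ attached to the two tori,
$$V-V'=E-E'+L(u'-u)+Q_0,\qquad Q_0\ge0,\qquad\int Q_0\,d\mu\asymp\Delta^2 .\tag{5.1}$$

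For flows, an invariant Lagrangian graph satisfies $\frac12|p|^2+V=E$. Subtracting the two equations gives (5.1) with $Q_0=\frac12|p'-p|^2$.

For maps, we have $\phi=\mathrm{id}+p-\nabla V$ and $\phi^{-1}=\mathrm{id}-p$. Both are bi-Lipschitz gradients of superlinear functions. A superlinear $C^1$ function with injective gradient is convex: after subtracting any tangent plane, its unique critical point is a global minimum. Hence $D\phi$ and $D\phi^{-1}$ are almost everywhere symmetric, with eigenvalues in $[M^{-2},M^2]$.

The function
$$\mathcal A(x,z)=\tfrac12|z-x|^2-V(x)+u(x)-u(z)+E$$
satisfies $\partial_x\mathcal A=\phi(x)-z$ and $\partial_z\mathcal A=\phi^{-1}(z)-x$. So $\mathcal A(x,\phi(x))$ is constant, and we choose $E$ to make it zero. Then
$$\mathcal A(x,z)\asymp|z-\phi(x)|^2 .\tag{5.2}$$
Subtracting $\mathcal A(x,\phi x)=0$ from $\mathcal A'(x,\phi x)$ gives (5.1), with
$$Q_0(x)=\mathcal A'(x,\phi x)\asymp|\phi x-\phi'x|^2\asymp|\phi'^{-1}\phi x-x|^2=|(p'-p)(\phi x)|^2 .$$

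In both cases, write $(u'-u)\circ U=\xi\cdot\theta+w(\theta)$, where $\xi=\int(p'-p)\,dx$ and $w$ is periodic. Then $|\xi|\le\Delta$ and $\|\nabla w\|_2\le C\Delta$. This proves (a).

Integrating (5.1) gives
$$\int(V-V')\,d\mu=E-E'+\xi\cdot\omega+\int Q_0\,d\mu .$$
Adding the same identity with the two tori exchanged proves (b).

For (c), invariance gives $\int LS\,d\mu=\int L'S\,d\mu'=0$. So it suffices to show that $\|(L-L')S\|_1\le C\Delta\|\nabla S\|_2$. For flows this is Cauchy–Schwarz. For maps, the interpolations $\phi_\tau=(1-\tau)\phi+\tau\phi'$ are uniformly bi-Lipschitz, by the convexity above. Hence
$$\|S\circ\phi-S\circ\phi'\|_1\le\|\phi-\phi'\|_2\int_0^1\|\nabla S\circ\phi_\tau\|_2\,d\tau\le C\Delta\|\nabla S\|_2 .\qquad∎$$

### 5.2. The random potential

Fix $a$ with $\max(r,5/2)<a<r_*$, and put $\delta=r_*-a$. Fix $b\in C_c^\infty(\mathbb R^m)$ with $b\ge0$ and $\sum_{i\in\mathbb Z^m}b(\cdot-i)=1$. For large dyadic $K$, let
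$$f_K(x)=K^{-a}\sum_{i\in\mathbb Z^m}\zeta_{K,\,i\bmod K}\;b(Kx-i),$$
where all the $\zeta_{K,i}$, $i\in(\mathbb Z/K)^m$, are independent standard Gaussians.

We have $\mathbb E\|f_K\|_{C^r}\le CK^{r-a}\sqrt{\log K}$. Given $V_0\in C^r$, the potential
$$V=V_0+\sum_{K\ge K_0}f_K\tag{5.3}$$
is therefore arbitrarily close to $V_0$ with high probability when $K_0$ is large. We prove that almost surely it has no KAM torus.

Put $\sigma=K^{-a-m/2}=K^{-2d+\delta}$. If $\zeta$ is the coefficient vector of $f=f_K$, then
$$\|f\|_2\le C\sigma|\zeta|,\qquad\|\nabla f\|_2\le C\sigma K|\zeta| .\tag{5.4}$$

There is also $c_0=c_0(M)\in(0,1)$ with the following property. For every fixed $M$-torus and every trigonometric polynomial $\varphi$ with spectrum in $|k|\le c_0K$,
$$\mathbb E\Big|\int(f\circ U)\,\varphi\Big|^2\ge c\,\sigma^2\|\varphi\|_2^2 .\tag{5.5}$$
To see this, regard $b_i=b(KU(\cdot)-i)$ as a partition of unity on the torus. Its members have masses $m_i\asymp K^{-m}$ and are supported in balls of radius $C/K$ with bounded overlap. Put $\varphi_i=m_i^{-1}\int b_i\varphi$. By Poincaré's inequality,
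$$\|\varphi\|_2^2=\sum_i m_i|\varphi_i|^2+\sum_i\int b_i|\varphi-\varphi_i|^2\le\sum_i m_i|\varphi_i|^2+CK^{-2}\|\nabla\varphi\|_2^2 .$$
For small $c_0$, the last term is at most $\frac12\|\varphi\|_2^2$. The left side of (5.5) equals $K^{-2a}\sum_i m_i^2|\varphi_i|^2$, so (5.5) follows.

Call $\omega$ *$K$-resonant* if some $k_0\in\mathbb Z^m$ satisfies
$$c_0K/4\le|k_0|\le c_0K/2,\qquad[k_0]_\omega\le K^{1-d+\delta/2}.$$
By Dirichlet's theorem, $[k]_\omega\le C|k|^{1-d}$ has infinitely many integer solutions. Hence **every** $\omega$ is $K$-resonant for infinitely many dyadic $K$.

**Proposition 5.** For each $M$ there is $\varepsilon>0$ such that the following holds for all large $K$. Let $W\in C^2(\mathbb T^m)$ be arbitrary. Let $\mathcal B\subset L^2$ be a closed ball of diameter $\varepsilon$. Let $\omega_0$ be $K$-resonant, with $|\omega_0|\le M$. Let $\mathcal E$ be the event that $W+f_K$ has an $M$-torus with $\mu\in\mathcal B$ and $|\omega-\omega_0|\le K^{-2d}$. Then
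$$\mathbb P(\mathcal E)\le C\exp(-cK^{2\delta/3}).$$

We first deduce Theorem C. Cover the $K$-resonant vectors of norm at most $M$ by $CK^{2dm}$ balls of radius $K^{-2d}$ centred at such vectors. Condition on all terms of (5.3) except $f_K$, and apply the proposition. The resulting probabilities are summable over dyadic $K$.

By Borel–Cantelli, almost surely there are only finitely many $K$ for which $V$ has an $M$-torus with $\mu\in\mathcal B$ and $K$-resonant frequency. Every frequency is resonant infinitely often, so $V$ has no $M$-torus with $\mu\in\mathcal B$. Countably many balls $\mathcal B$ cover $L^2$, and there are countably many $M$. Theorem C follows.

### 5.3. Proof of Proposition 5

We use Gaussian concentration [Le]: if $\Phi(\zeta)$ is a $\Lambda$-Lipschitz function of a standard Gaussian vector, then each of the events $\pm(\Phi-\mathbb E\Phi)\ge t\Lambda$ has probability at most $e^{-t^2/2}$.

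**Step 1: choice of a time scale.** Let
$$Z(T)=\#\{k\in\mathbb Z^m:\ |k|\le K,\ [k]_{\omega_0}\le1/T\}.$$
Let $Z_0(T)\le Z(T)$ count the vectors with $|k|\le c_0K/16$ and $[k]_{\omega_0}\le1/(20T)$.

Cut the ball $|k|\le K$ into boundedly many pieces of diameter at most $c_0K/16$. Cut the range of $k\cdot\omega_0$, taken modulo $1$ for maps, into intervals of length at most $1/(20T)$. Taking differences shows that each resulting class has at most $Z_0(T)$ elements. Counting classes gives, for $T,A\ge1$,
$$Z_0(T)\ge cZ(T),\qquad Z(T/A)\le CA\,Z(T),\qquad Z(T)\ge cK^{d-1}/T .\tag{5.6}$$

Let $T\ge1$ be the smallest power of $2$ with $\sigma\sqrt{Z(T)}\ge(KT)^{-2}$. Put $Z=Z(T)$ and $\rho=1/(KT)$. Since $Z\le CK^m$ and $a>5/2$, we have $T\ge cK^{1/4}$. Minimality gives
$$\rho^2\le\sigma\sqrt Z\le4\rho^2 .\tag{5.7}$$
Inserting the last bound of (5.6), we obtain
$$T\le CK^{d-1-2\delta/3},\qquad Z\ge cK^{2\delta/3},\qquad\rho\ge cK^{-d}.\tag{5.8}$$

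In Steps 2 and 3 we fix a **nonrandom** $M$-torus with $|\omega-\omega_0|\le K^{-2d}$, and write $f=f_K$. Let $k_0$ be the resonant vector of $\omega_0$. By (5.8), $[k_0]_\omega=o(1/T)$. Also $[k]_\omega-[k]_{\omega_0}=o(1/T)$, uniformly for $|k|\le K$.

**Step 2: a lower bound.** Choose a smooth cutoff $\chi$ supported in $|z|\le1/8$ and equal to $1$ on $|z|\le1/16$. Let $\Pi$ be the Fourier multiplier with symbol
$$\chi\Big(\frac{k-k_0}{c_0K}\Big)\cdot\frac1T\int_0^Te^{2\pi it\,k\cdot\omega}\,dt .$$
It is uniformly bounded on $L^1$ and $L^2$. Its symbol is supported in $c_0K/8\le|k|\le c_0K$. Thus $\Pi$ annihilates constants, and
$$\|\Pi L_\omega w\|_2\le C\rho\|\nabla w\|_2 .\tag{5.9}$$

The symbol has modulus at least $1/2$ at $k_0+k$ for every $k$ counted by $Z_0(T)$. By (5.5) and (5.6), for each $\theta$ the centred Gaussian variable $\Pi(f\circ U)(\theta)$ has second absolute moment at least $c\sigma^2Z$. Its first absolute moment is therefore at least $c\sigma\sqrt Z$. By symmetry, subtracting a constant cannot decrease that moment.

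For any fixed continuous $f^*$, it follows that
$$\mathbb E\|\Pi((f-f^*)\circ U)\|_1\ge c\sigma\sqrt Z .$$
By (5.4), this norm is a $C\sigma$-Lipschitz function of $\zeta$. Hence, with probability at least $1-e^{-cZ}$,
$$\|\Pi((f-f^*)\circ U)\|_1\ge c\rho^2 .\tag{5.10}$$

**Step 3: an upper bound.** Let $A$ be a large power of $2$, to be chosen independently of $K$. The constants below do not depend on $A$. Put $\tau=T/A$, which is a positive integer for large $K$. Define
$$G=\frac1\tau\int_0^\tau f\circ\phi^t\,dt,\qquad S=-\frac1\tau\int_0^\tau\!\!\int_0^tf\circ\phi^{t'}\,dt'\,dt .$$
Then $f=G+LS$.

The maps $\phi^t$ are uniformly bi-Lipschitz. The values of $(f,\nabla f)$ at $\phi^tx$ and $\phi^{t'}x$ are independent unless
$$\operatorname{dist}((t-t')\omega,\mathbb Z^m)\le C'/K .$$
Let $R$ be the proportion of pairs $(t,t')\in[0,\tau)^2$ satisfying this inequality. Then
$$\mathbb E\|G\|_2^2\le CK^{-2a}R,\qquad\mathbb E\|\nabla S\|_2^2\le CK^{2-2a}\tau^2R .$$

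A suitable multiple of a Fejér kernel of order $cK$ is nonnegative, is at least $1$ on the ball of radius $C'/K$, and has Fourier coefficients in $[0,CK^{-m}]$ supported in $|k|\le K$. Average it over the points $(t-t')\omega$. A dyadic decomposition and (5.6) give
$$R\le CK^{-m}\sum_{|k|\le K}\min\big(1,(\tau[k]_\omega)^{-2}\big)\le CK^{-m}AZ .$$
Thus $\mathbb E\|G\|_2\le C\sigma\sqrt{AZ}$ and $\mathbb E\|\nabla S\|_2\le C\sigma K\tau\sqrt{AZ}$.

By (5.4), these two norms have Lipschitz constants $C\sigma$ and $C\sigma K\tau$ as functions of $\zeta$. Use (5.7) and $K\tau=1/(A\rho)$. With probability at least $1-2e^{-cZ}$,
$$f=G+LS,\qquad\|G\|_2\le C\sqrt A\,\rho^2,\qquad\|\nabla S\|_2\le C\rho/\sqrt A .\tag{5.11}$$

**Step 4: two independent samples.** The triples $(p,U,\omega)$ allowed in the definition of $\mathcal E$ range over a compact metric space. The relation between $\zeta$ and such a triple is closed, because $\mathcal B$ is weakly closed. By the Kuratowski–Ryll-Nardzewski theorem, we may select a torus as a Borel function of $\zeta\in\mathcal E$.

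Take two independent samples $f$ and $f'$. When both belong to $\mathcal E$, let $\mathcal T$ and $\mathcal T'$ be the selected tori.

Condition on $f$. Then (5.10), with $f^*=f$, and (5.11) apply to $f'$ relative to $\mathcal T$. Condition instead on $f'$. Then (5.11) applies to $f$ relative to $\mathcal T'$. So the probability that both samples belong to $\mathcal E$ and one of these estimates fails is at most $5e^{-cZ}$.

Suppose that both belong to $\mathcal E$ and all these estimates hold. Apply Lemma 4 to $W+f$ and $W+f'$. Part (a), together with (5.9) and (5.10), gives $c\rho^2\le C\rho\Delta+C\Delta^2$. Hence
$$\Delta\ge c\rho .$$
Parts (b) and (c), together with (5.11) and $\|\mu-\mu'\|_2\le\varepsilon$, give
$$\Delta^2\le C\varepsilon\sqrt A\,\rho^2+C\rho\Delta/\sqrt A+CK^{-2d}\Delta .$$
Dividing by $\Delta^2$ and using (5.8), we get
$$1\le C\big(\varepsilon\sqrt A+A^{-1/2}+K^{-d}\big).$$
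This is false if $A$ is large, $\varepsilon=1/A$, and $K$ is large.

Therefore $\mathbb P(\mathcal E)^2\le5e^{-cZ}$, and (5.8) completes the proof. ∎

## 6. Proof of Theorem D

The proof of (5.2) applies to every invariant Lipschitz Lagrangian graph of $F_V$, since $\phi$ and $\phi^{-1}$ are then Lipschitz. So orbits on such a graph minimize
$$\sum_t\big(\tfrac12|x_{t+1}-x_t|^2-V(x_t)\big)$$
with fixed endpoints.

Let $\tau$ be a large integer and put $\chi_t=\sin(\pi t/\tau)$. Taking the second variation in the direction $\chi_te_1$ on one block of length $\tau$ gives
$$\sum_{l\tau\le t<(l+1)\tau}\chi_t^2\,\partial_1^2V(x_t)\le\pi^2/\tau\qquad\text{for every }l .\tag{6.1}$$
We construct $V$ so that (6.1) fails for most initial conditions.

We choose parameters $J,\theta,\gamma,K$ in this order. Let $e(x)=\operatorname{sign}\cos(2\pi\,x\cdot e_1)$. On $(0,1)$, this function of the first coordinate is orthogonal to affine functions. Hence there is $b\in C_c^\infty((0,1)^n)$ with $\|\partial_1^2b-e\|_2\le\theta$. Extend $b$ periodically, and put
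$$\tau=\lfloor\gamma K^n\rfloor,\qquad q=\pi^2K^{-2}\tau^{-3/2}.$$
Divide $\mathbb T^n$ into $K^n$ cubes of side $1/K$. On each cube set $V(x)=\pm q\,b(Kx)$, with independent uniformly distributed signs. Then $V$ is smooth, and
$$\|V\|_{C^r}\le C(b,\gamma)\,K^{\,r-2-3n/2}\longrightarrow0\qquad(K\to\infty).$$

Choose $(x_0,y_0)$ uniformly in $\mathbb T^n\times[0,1]^n$. Until it first revisits a cube, the orbit has the same law as the auxiliary process
$$y_{t+1}=y_t-qK\epsilon_t\nabla b(Kx_t),\qquad x_{t+1}=x_t+y_{t+1},$$
where the $\epsilon_t$ are independent signs. It suffices to bound two probabilities for this process.

**The probability of satisfying (6.1).** For the auxiliary process, (6.1) reads
$$\sum_{l\tau\le t<(l+1)\tau}\chi_t^2\,\epsilon_t\,\partial_1^2b(Kx_t)\le\sqrt\tau .\tag{6.2}$$
Each step preserves Lebesgue measure on $\mathbb T^{2n}$, so each $x_t$ is uniformly distributed.

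The variables $\epsilon_te(Kx_t)$ are independent signs. By the central limit theorem, for large $\tau$ each block sum $\sum\chi_t^2\epsilon_te(Kx_t)$ exceeds $2\sqrt\tau$ with probability at least an absolute constant $c>0$. Different blocks are independent.

The errors $\epsilon_t(\partial_1^2b-e)(Kx_t)$ are martingale differences of variance at most $\theta^2$. Their weighted sum over a block exceeds $\sqrt\tau$ in modulus with probability at most $\theta^2$.

So (6.2) holds for all $0\le l<J$ with probability at most $(1-c)^J+J\theta^2$. Choose $J$ and then $\theta$ to make this at most $\eta/2$.

**The probability of revisiting a cube.** The process $y_t-y_0$ is a martingale. Hence
$$\mathbb E\max_{t\le J\tau}|x_t-x_0-ty_0|\le C(b)\,qK(J\tau)^{3/2}=C(b,J)/K .$$
Outside an event of probability $\eta/4$, this maximum is at most $R/K$, where $R=R(b,J,\eta)$ does not depend on $\gamma$.

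In that case, a revisit by time $J\tau$ requires
$$\operatorname{dist}(ty_0,\mathbb Z^n)\le(2R+\sqrt n)/K$$
for some $1\le t\le J\tau$. This has probability at most $CJ\gamma(2R+\sqrt n)^n$, which is at most $\eta/4$ for small $\gamma$.

For large $K$, the measure of the initial conditions satisfying (6.1), averaged over the signs, is therefore at most $\eta$. Some choice of signs gives the required $V$. ∎
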